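\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{Aconj}{Action Dimension Conjecture}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{rmk}{Remark}

\newcommand{\wt}{\widetilde}
\newcommand{\gs}{\sigma}
\newcommand{\gG}{\Gamma}
\newcommand{\gD}{\Delta}
\newcommand{\gO}{\Omega}
\newcommand{\vk}{\operatorname{vk}}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\redh}{\overline{H}}
\newcommand{\OL}{{OL}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\QQ}{\mathbb{Q}}
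\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}

\begin{document}

\title{Action dimensions of right-angled Artin groups:\\ all degrees, and the exceptional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $A_L$ be the right-angled Artin group of a finite flag complex $L$. We show that if the reduced mod $2$ homology of $L$ is nonzero in any degree $l$, then $A_L$ does not act properly on a contractible manifold of dimension less than $2l+2$. This proves the Action Dimension Conjecture of Davis and Okun for all right-angled Artin groups. We also determine the action dimension of $A_L$ for every $2$-dimensional $L$. It equals $6$ exactly when $H^2(L;\zz)\ne0$, so in this dimension odd torsion is an obstruction as well.
\smallskip

\noindent\textbf{AMS classification numbers}. Primary: 20F36, 20F65, 57Q35.
\end{abstract}

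\section*{Introduction}

For a discrete group $\gG$, let $\actdim\gG$ be the least $n$ such that $\gG$ acts properly on some contractible $n$-manifold. This is the \emph{action dimension} of $\gG$. We study it for the right-angled Artin group (RAAG) $A_L$ of a finite flag complex $L$. If $\dim L=k$, then $A_L$ has a classifying space of dimension $k+1$, and thickening it gives $\actdim A_L\le 2k+2$.

The usual source of lower bounds is the mod $2$ van Kampen obstruction. A free involution on a space determines a class $w\in H^1(\,\cdot\,;\zz/2)$ of the orbit space. For a finite complex $K$, take the involution which interchanges the entries of a pair of distinct points of $K$, and put $\vk^m(K)=w^m$. Let $\OL$ be the octahedralization of $L$ (see Section~\ref{s:prelim}). The cone on $\OL$ embeds coarsely in $A_L$, so a theorem of Bestvina, Kapovich and Kleiner \cite{bkk} gives
\begin{equation}\label{e:bkk}
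\vk^m(\OL)\neq0\quad\Longrightarrow\quad\actdim A_L\ge m+2 .
\end{equation}

Avramidi, Davis, Okun and Schreve \cite{ados} analyzed this obstruction in the top degree. They proved that $\actdim A_L=2k+2$ if $\redh_k(L;\zz/2)\ne0$, and that $\actdim A_L\le 2k+1$ if $\redh_k(L;\zz/2)=0$ and $k\ne2$. Two problems remained.

The first concerns homology in degrees $l<k$. The argument of \cite{ados} applies to an $l$-cycle only under an extra combinatorial hypothesis, called there the $*$-condition. The main lower bounds obtained later for general Artin groups \cite{dh} and for graph products \cite{dls} also assume homology in the top degree.

The second is the case $k=2$, where the van Kampen obstruction is incomplete. If $L$ lies in a contractible $2$-complex, then $\actdim A_L\le5$ by work of Le \cite{le} and Davis, Le and Schreve \cite{dls}. In the other direction, let $L$ be obtained by attaching a disk to a circle by a map of odd degree $>1$. Avramidi and Nguy$\tilde{\hat{\mathrm e}}$n-Phan \cite{an} showed that $\OL$ has no PL embedding in $S^4$ if the triangulation is fine enough. This rules out one way of constructing a $5$-manifold, but does not bound the action dimension.

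We solve both problems. For a triangle $\gD$ of $L$, let $L-\gD$ be the full subcomplex on the remaining vertices. A \emph{fin opposite to $v\in\gD$} is a vertex of $L-\gD$ adjacent to the other two vertices of $\gD$. Call $L$ \emph{two-sided} if, for each triangle $\gD$, the components of $L-\gD$ can be colored with two colors so that, for each $v\in\gD$, no fin opposite to $v$ has the same color as a neighbor of $v$ in $L-\gD$.

\begin{mainthm}
Let $L$ be a finite flag complex.
\begin{enumerate}[\upshape(1)]
\item If $\redh_l(L;\zz/2)\neq0$ for some $l\ge0$, then $\vk^{2l}(\OL)\ne0$. Hence
\[ \actdim A_L\ge 2l+2 . \]
\item If $\dim L=2$, then
\[
\actdim A_L=
\begin{cases}
6,&\text{if $H^2(L;\zz)\neq0$;}\\
5,&\text{if $H^2(L;\zz)=0$ and $L$ is not two-sided;}\\
4,&\text{if $L$ is two-sided and is not a single triangle;}\\
3,&\text{if $L$ is a single triangle.}
\end{cases}
\]
\end{enumerate}
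\end{mainthm}

By part (2), the upper bound of \cite{ados} is false without the hypothesis $k\ne2$. Indeed, if $H^2(L;\zz)=\zz/p$ with $p$ an odd prime, then $H_2(L;\zz/2)=0$ and even the integral van Kampen obstruction of $\OL$ vanishes in degree $4$, and yet $\actdim A_L=6$. We also get an extension of the result of \cite{an}.

\begin{cor}[cf.~Corollary~\ref{c:embed}]
If $L$ is a flag $2$-complex with $H^2(L;\zz)\neq0$, then $\OL$ has no PL embedding in $S^4$.
\end{cor}

Part (1) is motivated by a conjecture about $\ell^2$-Betti numbers.

\begin{Aconj}[Davis--Okun \cite{do}]
If $b^{(2)}_i(\gG)\ne0$, then $\actdim\gG\ge2i$.
\end{Aconj}

\begin{cor}[cf.~Theorem~\ref{t:conj}]
The Action Dimension Conjecture holds for every RAAG, and more generally for every Artin group which satisfies the $K(\pi,1)$-Conjecture.
\end{cor}

To prove part (1) we replace the deleted join of $\OL$ by a smaller complex, made of spheres which are connected enough for obstruction theory to apply. Smith theory then supplies the necessary cycle. The way we combine dual cells with spheres is suggested by the homotopy models for arrangements in \cite{zz}.

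The lower bound in part (2) comes from a different obstruction. In a $5$-manifold, the $3$-torus of a triangle has codimension two. Each fin gives a $2$-torus at infinity, and these tori have twisted linking numbers in $\zz[[s-1]]$. The linking numbers satisfy a quadratic relation, and integrality forces the relevant solutions to be powers of $s$. The relation is a twisted analog of the Arnold relation, which Arone and Krushkal \cite{ak} used to obstruct embeddings of $2$-complexes (see also \cite{kr}). As a functional equation, it is a scalar form of the associative Yang--Baxter equation, cf.~\cite{pol}. For the upper bound of $5$ we combine the gluing method of \cite{le,dls} with a theorem of Kervaire \cite{ker}.

\begin{rmk}
By \cite{ados}, the bound in part (1) is attained for every $l$, and for $l\ge3$ it fails if $\zz/2$ is replaced by $\zz/p$ with $p$ odd. We do not determine $\actdim A_L$ for all $L$ of dimension $\ge3$.
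\end{rmk}

\numberwithin{equation}{section}

\section{Octahedralization and deleted joins}\label{s:prelim}

\paragraph{RAAGs.}
Let $V$ be the vertex set of $L$. We identify a simplex of $L$ with its set of vertices. The group $A_L$ has generators $g_v$, $v\in V$, which commute when the vertices are adjacent. A full subcomplex of $L$ defines a subgroup of $A_L$. The \emph{Salvetti complex} $X_L\subset(S^1)^V$ is the union of the coordinate tori $T^\gs$, $\gs\in L$. It is a classifying space for $A_L$. The lifts of these tori through a base vertex of the universal cover $\wt X_L$ form a copy of $\bigcup_\gs\rr^\gs$. The inclusion $X_L\subset (S^1)^V$ lifts to a $1$-Lipschitz map $\wt X_L\to\rr^V$, which is the inclusion on this copy.

The \emph{octahedralization} $\OL$ has vertices $v^\pm$, $v\in V$. Its simplices are the simplices of $L$ with a sign chosen at each vertex. The \emph{deleted join} $J\subset\OL*\OL$ consists of the simplices $\gs*\tau$ with $\gs$ and $\tau$ disjoint (one of them may be empty). Interchanging the factors is a free involution of $J$. All involutions will be denoted by $\iota$.

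\paragraph{The complex $B$.}
A \emph{non-edge} is a pair of distinct nonadjacent vertices of $L$. Define a $\gD$-complex $B$ with vertex set $V$ as follows. A simplex of $B$ is a nonempty set $S\subset V$ together with a direction on each non-edge in $S$, such that no vertex is both a head and a tail. Faces are obtained by restricting to subsets of $S$. Closed simplices are embedded, but several of them may have the same vertices. Reversing all directions defines an involution of $B$ which fixes the vertices. Since $L$ is flag, the invariant simplices are exactly those of $L$.

If $a$ and $b$ are simplices of $L$, every non-edge in $a\cup b$ joins $a-b$ to $b-a$. Direct it from $a$ to $b$. This defines an equivariant simplicial map
\[ \pi:L*L\to B, \]
which sends both copies of a vertex $v$ to $v$.

Let $OB$ be the $\gD$-complex whose simplices are those of $B$ with a sign chosen at each vertex. Reversing all directions and all signs is a free involution of $OB$. The part $O\beta$ of $OB$ lying over a closed simplex $\beta$ is a sphere of dimension $\dim\beta$, and $\iota(O\beta)=O(\iota\beta)$.

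\begin{lemma}\label{l:OB}
If $w^{m+1}\ne0$ on $OB/\iota$, then $\vk^m(\OL)\neq0$.
\end{lemma}

\begin{proof}
Define an equivariant simplicial map $J\to OB$, lying over $\pi$, by sending $v^\pm$ in the first factor to $v^\pm$, and $v^\pm$ in the second factor to $v^\mp$. This is well defined, because a vertex of $L$ which occurs in both factors of a simplex of $J$ occurs with opposite signs.

Consider a point in an open simplex of $OB$. To lift it to $J$, we must give the barycentric coordinate of each tail to the first factor and that of each head to the second. The coordinate of any other vertex can be divided arbitrarily between the factors: since $L$ is flag, the vertices which are not heads span a simplex of $L$, and so do those which are not tails. So all point inverses are cubes. By the Vietoris--Begle theorem, $J/\iota\to OB/\iota$ is an isomorphism on cohomology.

Finally, $J/\iota$ is the union of two open sets. One retracts to the quotient of the simplicial deleted product of $\OL$, on which $w^m$ is $\vk^m(\OL)$. The other retracts to $\OL$, and the double cover is trivial over it. Thus $\vk^m(\OL)=0$ implies $w^{m+1}=0$.
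\end{proof}

\section{Some chains in \texorpdfstring{$B$}{B}}\label{s:chains}

In this section coefficients are in $\zz/2$, and $N=1+\iota$. Give $S^m$ its standard equivariant cell structure, with hemispheres $e_i$ and $\iota e_i$ in each dimension $i\le m$. A \emph{ladder of height $m$} in a cell complex with involution is a sequence of chains $\gamma_0,\dots,\gamma_m$ such that $\gamma_0$ is a sum of an odd number of vertices and $\partial\gamma_{i+1}=N\gamma_i$.

\begin{lemma}\label{l:ladder}
If a cell complex $X$ with a free cellular involution has a ladder of height $m$, then $w^m\ne0$ on $X/\iota$.
\end{lemma}

\begin{proof}
The rule $e_i\mapsto\gamma_i$ defines an equivariant chain map $C_*(S^m)\to C_*(X)$ which preserves the augmentation. Its composition with the classifying map to $C_*(S^\infty)$ is equivariantly chain homotopic to the inclusion. So $w^m$ takes the value $1$ on the image of $\gamma_m$ in $X/\iota$.
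\end{proof}

\begin{lemma}\label{l:smith}
Let $z$ be an $l$-cycle of $L$, $l\ge1$. There are chains $c_j\in C_j(B)$, $l\le j\le 2l+1$, such that
\[ \partial c_{l+1}=Nc_l+z,\qquad \partial c_{j+1}=Nc_j\quad(l<j\le 2l). \]
\end{lemma}

\begin{proof}
Let $K$ be the support of $z$ and let $X$ be the barycentric subdivision of $K*K$. The fixed subcomplex $F\subset X$ is the barycentric subdivision of the diagonal copy of $K$, so it has dimension $l$. Every invariant chain of $X$ is uniquely the sum of a chain in the image of $N$ and a chain of $F$. Starting from the invariant cycle $z*z$, we can therefore successively choose chains of $X$ with
\[
z*z=Nc_{2l+1},\qquad \partial c_{j+1}=Nc_j\quad(j>l),\qquad \partial c_{l+1}=Nc_l+z',
\]
where $z'\in C_l(F)$.

The chain $z'$ does not depend on the choices. Indeed, if we start from $0$ instead of $z*z$, then $c_{2l+1}=Nb_{2l+1}$ and, inductively, $c_j=\partial b_{j+1}+Nb_j$ for $j>l$ and suitable $b_j$. Hence $\partial c_{l+1}=N\partial b_{l+1}$ and $z'=0$. The same argument works for chains modulo an invariant subcomplex.

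For an $l$-simplex $a$ of $K$, work modulo the complement of the interior of $a*a$. Let $x_0,\dots,x_l,y_0,\dots,y_l$ be the barycentric coordinates on $a*a$. We may then take $c_l=0$ and, for $0\le i\le l$,
\[ c_{l+1+i}=\{x_i\ge y_i,\ \ x_j=y_j\text{ for all } j>i\}. \]
This shows that $z'$ contains the whole diagonal copy of $a$. So $z'$ is the subdivision of $z$.

Now order $V$. Send the barycenter of $a*b$ to the least vertex of $a\cup b$, and send a simplex of $X$ in $a*b$ to the face of $\pi(a*b)$ spanned by the images of its vertices. This is an equivariant simplicial map $X\to B$. On $F$ it is a simplicial approximation to the identity of $K$, so it takes $z'$ to $z$. The images of the $c_j$ are the required chains.
\end{proof}

\paragraph{Dual cells.}
Let $\beta$ be a simplex of $B$ with vertex set $S$, and let $\emptyset\ne\rho\subset S$. The \emph{dual cell} $D(\rho,\beta)$ consists of the points of $\beta$ whose largest barycentric coordinate is attained at every vertex of $\rho$. It is a cube of dimension $|S|-|\rho|$. These cubes subdivide $B$, and
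\[
\partial D(\rho,\beta)=\sum_{v\in S-\rho}\bigl(D(\rho\cup v,\beta)+D(\rho,\beta-v)\bigr).
\]
For an $l$-cochain $\mu$ on the full simplex on $V$, put $\mu\cap\beta=\sum_{\rho}\mu(\rho)D(\rho,\beta)$, where $\rho$ ranges over the $(l+1)$-element subsets of $S$. This operation commutes with $\iota$, lowers dimension by $l$, and satisfies
\begin{equation}\label{e:cap}
\partial(\mu\cap c)=\mu\cap\partial c+\delta\mu\cap c .
\end{equation}

\paragraph{The complex $E$.}
Fix $l$, and regard the disk $D^{l+1}$ as the cone on the cell complex $S^l$, with the antipodal involution. Let $E\subset B\times D^{l+1}$ be the union of the cells $D(\rho,\beta)\times e$ such that either
\begin{itemize}
\item $|\rho|\ge l+1$ and $e$ is a cell of $S^l$, or
\item $|\rho|\ge l+2$, $\rho\notin L$, and $e$ is any cell of $D^{l+1}$.
\end{itemize}
This is a subcomplex, and it is invariant under the diagonal involution.

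\begin{lemma}\label{l:E}
The involution on $E$ is free, and there is an equivariant map $E\to OB$.
\end{lemma}

\begin{proof}
In the first case $\iota e\ne e$, and in the second $\iota\beta\neq\beta$. In both cases $D(\rho,\beta)\times e$ has dimension at most $\dim\beta$. Thus any map from its boundary to the sphere $O\beta$ extends over the cell. So we can construct the map by induction on skeleta, one orbit of cells at a time, sending $D(\rho,\beta)\times e$ into $O\beta$.
\end{proof}

\section{Linking at infinity}\label{s:linking}

In this section $\dim L=2$, and $A_L$ acts properly on a contractible $n$-manifold $M$, where $n$ is $4$ or $5$. Passing to the interior, we assume that $M$ has no boundary. Composing the action with the injective endomorphism $g_v\mapsto g_v^2$, we assume that it preserves orientation.

Fix a triangle $\gD=\{v_1,v_2,v_3\}$, with indices read mod $3$. Put $L'=L-\gD$, and let $L_i\subset L'$ be the full subcomplex on the neighbors of $v_i$. The fins opposite to $v_i$ are said to have \emph{type $i$}. They are the vertices of $L_{i+1}\cap L_{i+2}$. Since $L$ has no $3$-simplices, a fin of type $i$ is not in $L_i$, and no two of the $L_i$ share an edge.

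The oriented manifold $W=M/A_\gD$ is homotopy equivalent to $T^3$. Let $\xi_1,\xi_2,\xi_3$ be the basis of $H^1(W)$ dual to the $g_{v_i}$.

\paragraph{The map $f$.}
Let $Z\subset T^3\times L'$ consist of the pairs $(q,y)$ such that $q_i=0$ unless $y\in L_i$. It contains $L'=0\times L'$ and the products $S^1_i\times L_i$. Over a fin $x$ of type $i$ lies a $2$-torus $T_x\subset Z$, which we orient by its coordinates $i+1,i+2$. Regard $L'$ as a subset of the standard simplex in $\rr^{V-\gD}$. The formula $(q,y,r)\mapsto q+ry\in\bigcup\rr^\gs$ defines a map $Z\times[0,\infty)\to\wt X_L/A_\gD$. Choose an equivariant map $\wt X_L\to M$ and compose to get
\[ f:Z\times[0,\infty)\to W . \]

The map $\wt X_L/A_\gD\to W$ is proper and has point inverses of uniformly bounded diameter, because $X_L$ is compact. The $1$-Lipschitz map $\wt X_L/A_\gD\to\rr^{V-\gD}$ takes $q+ry$ to $ry$. It follows that $f$ is proper, and that
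\begin{equation}\label{e:diverge}
f(Z_1\times[0,\infty))\cap f(Z_2\times[0,\infty))\ \text{ is compact}
\end{equation}
whenever the compact sets $Z_1,Z_2\subset Z$ have disjoint projections to $L'$. For a fin $x$, put $C_x=f(T_x\times[0,\infty))$.

\paragraph{The classes $u_x$.}
For an open set $U\subset W$, let $H^*_\infty(U)=\varinjlim H^*(U-K)$, where $K$ ranges over the compact subsets of $W$. We use the same notation for pairs, and we write $\int$ for the coboundary $H^{n-1}_\infty(W)\to H^n_c(W)=\zz$. A class in $H^*_\infty(W)$ can be restricted to $Z$ by means of $f(\,\cdot\,,r)$ with $r$ large. By \eqref{e:diverge}, a class in $H^*_\infty(W-C_x)$ can be restricted to any compact subset of $Z-T_x$.

The proper map $T_x\times[0,\infty)\to W$ has a Gysin homomorphism
\[ f_!:H^*(T_x)\to H^{*+n-3}_\infty(W,W-C_x), \]
obtained from the map on Borel--Moore homology by Poincar\'e--Alexander duality. Put $u_x=f_!(1)$. If a class $\alpha$ is defined on a neighborhood of $C_x$ outside a compact set, then
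\begin{equation}\label{e:proj}
u_x\alpha=f_!(\alpha|T_x),\qquad\text{and}\qquad \int u_x\alpha=\langle\alpha,T_x\rangle\ \text{ if }\deg\alpha=2 .
\end{equation}
The same holds for local coefficients which have been trivialized over $T_x$. Let $\bar u_x\in H^{n-3}_\infty(W;\zz)$ be the image of the integral class $u_x$. It vanishes on compact subsets of $Z-T_x$.

\begin{lemma}\label{l:end}
Suppose that $n=4$, or that $n=5$ and there are fins of all three types. Then $H^*_\infty(W)$ is a free $H^*(W)$-module with a basis $1,\theta$, where $\deg\theta=n-4$ and $\int\theta\xi_1\xi_2\xi_3=\pm1$.
\end{lemma}

\begin{proof}
By Poincar\'e duality for $W$ and for $T^3$, the $H^*(W)$-module $H^*_c(W)$ is free on one generator $\omega$, of degree $n-3$. Let $e$ be the image of $\omega$ in $H^*(W)$. If $n=4$, then $2e\omega=2\omega^2=0$, so $e=0$. If $n=5$, then $e$ vanishes on the tori $T_x$, which generate $H_2(W)$, so again $e=0$. We get an exact sequence of modules $0\to H^*(W)\to H^*_\infty(W)\to H^{*+1}_c(W)\to0$. Let $\theta$ be a preimage of $\omega$.
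\end{proof}

\begin{lemma}\label{l:twosided}
If $n=4$, then $L$ is two-sided.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:end}, $W$ has two ends, and we may take $\theta$ to be the characteristic function of either one. Color each component of $L'$ by the end to which $f$ sends it. Suppose that a fin $x$ of type $i$ and a vertex $y\in L_i$ both go to the end where $\theta=1$. Write $\theta\bar u_x=\theta\sum m_j\xi_j$. Taking $\alpha=\theta\xi_{i+1}\xi_{i+2}$ in \eqref{e:proj} gives $m_i=\pm1$. So $\bar u_x$ is nonzero on the circle $S^1_i\times y$. This is impossible, since that circle lies in $Z-T_x$.
\end{proof}

\paragraph{Lifted fins.}
For the rest of this section, $n=5$ and there are fins of all three types. The classes $\xi_1,\xi_2,\xi_3,\theta$ define a map from the complement of a compact subset of $W$ to $T^4$, which induces an isomorphism $H^*(T^4)\cong H^*_\infty(W)$. By \eqref{e:proj}, $\bar u_x$ is Poincar\'e dual to the image of $T_x$ in $T^4$.

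Let $x$ and $y$ be fins of types $i+1$ and $i+2$. The intersection number of $T_x$ and $T_y$ in $T^4$ is, up to sign, $\theta(S^1_i\times x)-\theta(S^1_i\times y)$. It is also $\pm\langle\bar u_x,T_y\rangle=0$. So $\theta(S^1_i\times x)$ is the same for all fins $x\in L_i$. After subtracting a linear combination of the $\xi_i$ from $\theta$, we may assume that \emph{$\theta$ vanishes on every $T_x$}. For $x$ of type $i$ we then have
\begin{equation}\label{e:ux}
\bar u_x=\pm\theta\xi_i ,
\end{equation}
with a sign independent of $x$ and $i$. If $\gamma$ is a loop in $L_i$, then $\xi_i(\gamma)=0$, since $f(\,\cdot\,,0)$ is constant on $L'$. Evaluating \eqref{e:ux} on $S^1_i\times\gamma$ therefore gives
\begin{equation}\label{e:thetaLi}
\theta|L_i=0 .
\end{equation}

The class $\theta$ defines an infinite cyclic cover of the complement of a compact subset of $W$, and this pulls back to a cover $\wt Z\to Z$. A \emph{lifted fin} is a point of $\wt Z$ over a fin. For a lifted fin $x$, the type of $x$ and the sets $T_x$ and $C_x$ are those of the underlying fin.

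\begin{proposition}\label{p:link}
There are power series $P_{xy}(s)\in\zz[[s-1]]$, one for each ordered pair of lifted fins of different types, and a generator $t$ of the deck group, with the following properties.
\begin{enumerate}[\upshape(a)]
\item $P_{xy}(1)=1$.
\item $P_{x,ty}=sP_{xy}$ and $P_{tx,y}=s^{-1}P_{xy}$.
\item If $a,b,c$ have three different types and $s_1s_2s_3=1$, then in $\zz[[s_1-1,s_2-1]]$,
\begin{multline}\label{e:triple}
(s_1-1)P_{ba}(s_2)P_{ca}(s_3)+(s_2-1)P_{cb}(s_3)P_{ab}(s_1)\\
+(s_3-1)P_{ac}(s_1)P_{bc}(s_2)=0 .
\end{multline}
\item If $x$ has type $i$, and $y,y'$ are joined by a path lying over $L_i$, then $P_{xy}=P_{xy'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $\Lambda_m=\zz[s]/(s-1)^m$ as a local system near infinity, with monodromy $s^\theta$. It is an iterated extension of constant systems. By the Five Lemma,
\[ H^*_\infty(W;\Lambda_m)\cong H^*(T^4;\Lambda_m)=H^*(T^3)\otimes H^*(S^1;\Lambda_m), \]
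and this module is annihilated by $s-1$.

A lifted fin $x$, say of type $i$, trivializes the local system over $T_x$. So it determines a class $u_x\in H^2_\infty(W,W-C_x;\Lambda_m)$. By the exact sequence of the pair, there is a class
\[ \eta_x\in H^1_\infty(W-C_x;\Lambda_m)\qquad\text{with}\qquad\delta\eta_x=(s-1)u_x , \]
unique up to a class annihilated by $s-1$. Let $y$ be a lifted fin of another type, and let $j$ be the third type. In the trivialization given by $y$,
\[ \eta_x|T_y=P\xi_i+Q\xi_j,\qquad P,Q\in\Lambda_m . \]
The images of $P$ and $Q$ in $\Lambda_{m-1}$ are independent of the choice of $\eta_x$, and are compatible as $m$ varies. Define $P_{xy}$ to be the limit of the $P$'s. By \eqref{e:proj}, $\delta(\eta_x\xi_i)=(s-1)u_x\xi_i=0$. So $\eta_x\xi_i$ comes from $H^2_\infty(W;\Lambda_m)$ and is annihilated by $s-1$. Restricting it to $T_y$ gives $(s-1)Q=0$. Hence
\begin{equation}\label{e:restrict}
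\eta_x|T_y=P_{xy}(s)\,\xi_i\quad\text{modulo }(s-1)^{m-1}.
\end{equation}

(a) Take $m=2$. There is a cochain near infinity which extends a representative of $\eta_x$ and whose coboundary is $s-1$ times a representative of $u_x$. Its reduction mod $s-1$ represents a class $\zeta\in H^1_\infty(W;\zz)$. The Bockstein of the sequence $0\to\zz\to\Lambda_2\to\zz\to0$ takes $\zeta$ to $\bar u_x$. This Bockstein is multiplication by $\pm\theta$. So \eqref{e:ux} gives $\zeta\in\pm\xi_i+\zz\theta$, with a sign independent of $x$. Reversing the orientation of $W$ changes the sign of every $u_x$, so we may assume that the sign is $+$. Now restrict $\zeta$ to $T_y$.

(b) Translating a lifted fin by a generator of the deck group multiplies its trivialization by $s^{\pm1}$, and translating both fins leaves $P_{xy}$ unchanged.

(c) The equation is symmetric in $(a,s_1)$, $(b,s_2)$, $(c,s_3)$, so suppose that the types are $1,2,3$. Put $R=\zz[s_1,s_2]/(s_1-1,s_2-1)^{m-1}$. Change the coefficients of $\eta_a,\eta_b,\eta_c$ to $R$ by sending $s$ to $s_1,s_2,s_3$, respectively. Since $s_1s_2s_3=1$, the product $\eta_a\eta_b\eta_c$ lies in $H^3_\infty(W-C;R)$, where the coefficients are constant and $C=C_a\cup C_b\cup C_c$.

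By \eqref{e:diverge}, $H^4_\infty(W,W-C;R)$ is the direct sum of the corresponding groups for $C_a$, $C_b$ and $C_c$. The three components of $\delta(\eta_a\eta_b\eta_c)$ are
\[ (s_1-1)u_a\eta_b\eta_c,\qquad (s_2-1)u_b\eta_c\eta_a,\qquad (s_3-1)u_c\eta_a\eta_b . \]
By exactness, their sum vanishes in $H^4_\infty(W;R)$. Applying $\int$ and using \eqref{e:proj} and \eqref{e:restrict}, we get \eqref{e:triple} in $R$. Now let $m\to\infty$.

(d) The series $P_{xy}$ and $P_{xy'}$ are given by the values of $\eta_x$ on the lifted circles $S^1_i\times y$ and $S^1_i\times y'$. The product of $S^1_i$ with the path is a homotopy between these circles which lies over $Z-T_x$.
\end{proof}

\section{Some algebraic lemmas}\label{s:algebra}

We now draw consequences from properties (a)--(c) of Proposition~\ref{p:link}. In this section ``fin'' means ``lifted fin.'' Setting $s_3=1$ in \eqref{e:triple} gives
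\begin{equation}\label{e:sym}
P_{xy}(s)=sP_{yx}(s^{-1}).
\end{equation}
Write $\nabla=s\,d/ds$. The next lemma is where the odd primes enter.

\begin{lemma}\label{l:monomial}
If $a,b,c$ have three different types and $P_{ca}=P_{cb}$, then $P_{ca}$ is an integral power of $s$.
\end{lemma}

\begin{proof}
By \eqref{e:sym}, $P_{ac}=P_{bc}$. Call this series $P$, and put $G=(s-1)/P$, $\alpha=P_{ba}/P$ and $\beta=P_{ab}/P$. All three lie in $\zz[[s-1]]$. Since $P_{ca}(s_3)=s_3P(s_1s_2)$, equation \eqref{e:triple} becomes
\[ G(s_1s_2)=G(s_1)\alpha(s_2)+\beta(s_1)G(s_2). \]
Apply $\nabla$ repeatedly in the variable $s_2$ and set $s_2=1$. We find that $\nabla G=\alpha'(1)G+\beta$, and that every $\nabla^jG$ lies in $\mathcal M=\zz G+\zz\beta$. The leading terms of $\beta$ and $G$ are $1$ and $s-1$. So $\mathcal M$ is a $\nabla$-invariant subgroup with basis $G,\nabla G$, and it is a direct summand of the abelian group $\zz[[s-1]]$. Let $\chi$ be the characteristic polynomial of $\nabla$ on $\mathcal M$.

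Let $p$ be a prime. On $(\zz/p)[[s-1]]$, the operator $\nabla^p-\nabla$ is a continuous derivation which kills $s$, so it is zero. Hence $\nabla^p=\nabla$ on $\mathcal M/p\mathcal M$. Since $G$ is a cyclic vector, the minimal polynomial of $\nabla$ on $\mathcal M/p\mathcal M$ is the reduction of $\chi$. Therefore $\chi$ has distinct roots mod $p$.

Thus no prime divides the discriminant of $\chi$. As the discriminant is $0$ or $1$ mod $4$, it equals $1$, and the roots of $\chi$ are consecutive integers $\nu,\nu+1$. The only power series with $\chi(\nabla)G=0$, $G(1)=0$ and $G'(1)=1$ is $s^\nu(s-1)$. So $P=s^{-\nu}$.
\end{proof}

If $x$ is a fin whose type is not $j$, its \emph{$j$-profile} is the function $y\mapsto P_{yx}$ on the set of fins of type $j$. So each fin has two profiles. A profile is \emph{mixed} if it is shared by fins of two different types. By Lemma~\ref{l:monomial}, the values of a mixed profile are powers of $s$.

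\begin{lemma}\label{l:twins}
If two fins share a profile which is not mixed, then they share both profiles.
\end{lemma}

\begin{proof}
The two fins have the same type. Say they are $a$ and $a'$, of type $1$, and $P_{ba}=P_{ba'}$ for all $b$ of type $2$. Suppose $P_{ca}-P_{ca'}=(s-1)e(s)\ne0$ for some $c$ of type $3$. By \eqref{e:sym}, $P_{ac}-P_{a'c}=(1-s)e(s^{-1})$. Subtract the equations \eqref{e:triple} for $a$ and for $a'$, and cancel $(s_1-1)(s_3-1)$. The result is
\[ P_{ba}(s_2)e(s_3)=P_{bc}(s_2)e(s_2s_3). \]
Setting $s_3=1$ shows that $e(1)\ne0$ and that $\psi=P_{ba}/P_{bc}$ equals $e/e(1)$. So $\psi$ is independent of $b$, and $\psi(s_2s_3)=\psi(s_2)\psi(s_3)$. Hence $\nabla\psi=m\psi$, where $m=\psi'(1)\in\zz$, and so $\psi=s^m$. Then $a$ and $t^mc$ have the same $2$-profile, contrary to the assumption that this profile is not mixed.
\end{proof}

Write $x<y$ if $P_{xy}$ is a positive power of $s$. By \eqref{e:sym}, if $P_{xy}$ is any power of $s$, then exactly one of $x<y$ and $y<x$ holds. In that case, $t^{-m}y<x<t^my$ for all large $m$.

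\begin{lemma}\label{l:notriangle}
There are no fins with $a<b<c<a$.
\end{lemma}

\begin{proof}
Such fins have three different types. After translating $b$ and $c$, we may assume that $P_{ab}=P_{bc}=s$ and $P_{ca}=s^m$ with $m\ge1$. Then \eqref{e:triple} reads
\[ (s_1-1)s_3^m+(s_3^{-1}-s_1)+(1-s_3^{-1})s_1^{-m}=0 . \]
This is false, since only the first term contains a positive power of $s_3$.
\end{proof}

\paragraph{The graph $\cg$.}
Let $\cg$ be the simplicial graph whose vertices are the profiles, in which the two profiles of each fin are joined by an edge. The deck group acts freely on $\cg$, since $t$ multiplies a profile by $s$. Sending the $j$-profiles to $v_j$ defines a $t$-invariant simplicial map $\cg\to\partial\gD$. Identify $\partial\gD$ with $\rr/3\zz$ so that the midpoint of the edge opposite to $v_i$ is $i$.

\begin{lemma}\label{l:winding}
There is an integer $\kappa$ such that every path in $\cg$ from a point to its translate by $t^\lambda$ winds $\kappa\lambda$ times around $\partial\gD$.
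\end{lemma}

\begin{proof}
Such a path projects to a loop in $\cg/\langle t\rangle$, and both $\lambda$ and the winding number depend only on the free homotopy class of the loop. So we need only consider nonconstant, cyclically reduced edge loops. By Lemma~\ref{l:twins}, a profile which is not mixed has valence one. Hence every edge of such a loop comes from a fin both of whose profiles are mixed. Call these fins \emph{essential}. If some type does not occur among the essential fins, we can take $\kappa=0$. So assume that all three occur.

If $x$ and $y$ have different types and one of them is essential, then $P_{xy}$ is a power of $s$, so $x<y$ or $y<x$. We claim that $<$ has no directed cycle of essential fins. A shortest one has length at least $4$ by Lemma~\ref{l:notriangle}. Any two of its nonconsecutive terms have the same type, since otherwise there would be a shorter cycle. So it has the form $a<b<a'<b'<a$, where $a,a'$ have one type and $b,b'$ have another, say $j$. The $j$-profile of $a$ is shared by a fin $c$ of the third type, and so $b'<c<b$. Each of the possibilities $a'<c$ and $c<a'$ now contradicts Lemma~\ref{l:notriangle}. This proves the claim.

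Thus $<$ generates a partial order on the essential fins. Incomparable fins have the same type. They compare in the same way with the essential fins of the other types, and hence with all essential fins. So incomparability is an equivalence relation, its classes are linearly ordered, and consecutive classes have different types. There are finitely many $t$-orbits of fins, and $t^{-m}y<x<t^my$ for large $m$ when the types differ. So the classes are ordered like $\zz$.

We can therefore choose an integer-valued function $h$ on the classes which is congruent to the type mod $3$ and changes by $\pm1$ from each class to the next. Since $t$ preserves the order and the types, $h(tx)-h(x)$ is a constant $3\kappa$, with $\kappa\in\zz$.

Suppose that essential fins $x$ and $y$ share their $j$-profile. Then no essential fin of type $j$ lies between them, so $|h(y)-h(x)|\le1$. Hence the path in $\cg$ which runs from the midpoint of the edge of $x$, through this profile, to the midpoint of the edge of $y$, has displacement $h(y)-h(x)$ in $\rr/3\zz$. Summing along the loop, we get the total displacement $3\kappa\lambda$.
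\end{proof}

\section{Proof of the Main Theorem}

\subsection{The case where \texorpdfstring{$\redh_l(L;\zz/2)\ne0$}{mod 2 homology is nonzero}}

\begin{theorem}\label{t:alldegrees}
If $L$ is a flag complex and $\redh_l(L;\zz/2)\ne0$, then $\vk^{2l}(\OL)\ne0$.
\end{theorem}

\begin{proof}
The case $l=0$ is trivial, so let $l\ge1$. Choose a mod $2$ cycle $z$ and a cocycle $\mu$ of $L$, both of degree $l$, with $\mu(z)=1$. Extend $\mu$ by zero to the full simplex on $V$. Then $\delta\mu$ vanishes on the simplices of $L$. With the chains of Lemma~\ref{l:smith}, put
\[ \gamma_i=\delta\mu\cap c_{l+1+i}\quad(0\le i\le l),\qquad \gO=\mu\cap Nc_{2l+1}. \]
The $(l+1)$-chain $\gO$ is invariant. Since $Nc_{2l+1}$ is a cycle, \eqref{e:cap} gives $\partial\gO=N\gamma_l$. It also gives $\partial\gamma_{i+1}=N\gamma_i$. If we regard $\mu$ as an invariant cochain on $B$, then the number of vertices in $\gamma_0$ is, mod $2$,
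\[ \delta\mu(c_{l+1})=\mu(Nc_l+z)=\mu(z)=1 . \]

Let $o$ be the center of $D^{l+1}$ and let $\hat e_j$ be the cone on $e_j$. The chains $\gamma_i\times o$ and
\[ \omega_j=\gO\times e_j+\partial\gO\times\hat e_j\qquad(0\le j\le l) \]
lie in $E$. Indeed, the cells of $\gO$ have $|\rho|=l+1$, while those of $\gamma_i$ and $\partial\gO$ have $|\rho|=l+2$ and $\rho\notin L$. From $\partial\hat e_0=e_0+o$ and $\partial\hat e_j=e_j+N\hat e_{j-1}$ we get
\[ \partial\omega_0=\partial\gO\times o=N(\gamma_l\times o),\qquad \partial\omega_j=N\omega_{j-1}\quad(j\ge1). \]
So $\gamma_0\times o,\dots,\gamma_l\times o,\omega_0,\dots,\omega_l$ is a ladder of height $2l+1$ in $E$. By Lemmas~\ref{l:ladder} and~\ref{l:E}, $w^{2l+1}\ne0$ on $OB/\iota$. Now apply Lemma~\ref{l:OB}.
\end{proof}

Together with \eqref{e:bkk}, this proves part (1) of the Main Theorem. Part (2) is the combination of the next three theorems.

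\subsection{The case where \texorpdfstring{$\dim L=2$ and $H^2(L;\zz)\ne0$}{dim L = 2 and second cohomology is nonzero}}

\begin{theorem}\label{t:six}
If $L$ is a flag $2$-complex and $H^2(L;\zz)\ne0$, then $\actdim A_L=6$.
\end{theorem}

\begin{proof}
For some prime $p$ there is a nonzero $2$-cycle $z$ with coefficients in $\zz/p$. Choose a triangle $\gD$ whose coefficient $c$ is nonzero. In the notation of Section~\ref{s:linking}, write
\[ z=c\,[v_1,v_2,v_3]+\sum_i[v_{i+1},v_{i+2}]*x_i+\sum_i v_i*y_i+z', \]
where $x_i$ is a $0$-chain on the fins of type $i$, $y_i$ is a $1$-chain of $L_i$, and $z'$ is a $2$-chain of $L'$. The equation $\partial z=0$ says that the coefficients of $x_i$ add up to $-c$, that $\partial y_i=x_{i+1}-x_{i-1}$, and that
\[ y:=y_1+y_2+y_3=-\partial z' . \]
In particular, there are fins of all three types.

Put $L_*=L_1\cup L_2\cup L_3$. Choose a map $\varphi:L_*\to\partial\gD$ which sends the fins of type $i$ to the midpoint of the edge opposite to $v_i$, and sends $L_i$ into the arc formed by the two half-edges at $v_i$. Let $d\in H^1(L_*;\zz)$ be the pullback of a generator. The formula for $\partial y_i$ shows that $d(y)=\pm c\ne0$.

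Suppose that $\actdim A_L\le5$. After taking a product with a Euclidean space, we have a proper action on a contractible $5$-manifold, so Sections~\ref{s:linking} and~\ref{s:algebra} apply. We claim that $d=\pm\kappa\,\theta|L_*$, where the sign depends only on the choice of $t$.

An edge loop in $L_*$ which contains no fin lies in a single $L_i$, and both classes vanish on it by \eqref{e:thetaLi}. Any other edge loop $\gamma$ is cut by its fins into paths, each of which lies in some $L_i$. Lift $\gamma$ to $\wt Z$, starting at a lifted fin $x$ and ending at $t^{\pm\theta(\gamma)}x$. By Proposition~\ref{p:link}(d), the endpoints of a lifted path over $L_i$ share their $i$-profile. So $\gamma$ determines a path in $\cg$, from the midpoint of the edge of $x$ to its translate by $t^{\pm\theta(\gamma)}$, with the same winding number as $\varphi(\gamma)$. The claim follows from Lemma~\ref{l:winding}.

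But $\theta$ is defined on all of $L'$, and $y$ is a boundary in $L'$. Hence $d(y)=\pm\kappa\,\theta(y)=0$, a contradiction.
\end{proof}

\begin{corollary}\label{c:embed}
If $L$ is a flag $2$-complex and $H^2(L;\zz)\ne0$, then $\OL$ has no PL embedding in $S^4$.
\end{corollary}

\begin{proof}
A $2$-complex which PL embeds in $S^4$ is a subcomplex of a triangulation of $S^4$ \cite[Section~2]{an}. If the flag complex $\OL$ is a subcomplex of such a triangulation, then $\actdim A_L\le5$ by \cite[Proposition~1.1 and Lemma~1.2]{ados}.
\end{proof}

\subsection{The case where \texorpdfstring{$\dim L=2$ and $H^2(L;\zz)=0$}{dim L = 2 and second cohomology vanishes}}

\begin{theorem}\label{t:five}
If $L$ is a flag $2$-complex and $H^2(L;\zz)=0$, then $\actdim A_L\le5$.
\end{theorem}

\begin{proof}
The hypothesis means that $H_2(L)=0$ and $H_1(L)$ is free. Connect the components of $L$ by arcs and attach disks along a basis of the first homology. The result is an acyclic $2$-complex. It has a flag triangulation in which $L$ is a full subcomplex \cite[Lemma~1.2]{ados}. So we may assume that $L$ is acyclic.

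Following the method of \cite{le,dls}, we first glue together $5$-manifolds $M_\gs$, one for each nonempty simplex $\gs$ of $L$. In each circle $S^1_v$ choose an arc $I_v$ around the base point.
\begin{itemize}
\item For a triangle $\gD$, let $\gD'$ be the hexagon obtained by cutting off its corners, and put $M_\gD=T^\gD\times\gD'$.
\item For an edge $e$, let $e'$ be its middle third, and put $M_e=T^e\times e'\times D_e$, where $D_e$ is a $2$-disk. Embed the arcs $I_w$, for $w$ in the link of $e$, disjointly in $\partial D_e$. Glue $M_e$ to $M_{e\cup w}$ along $T^e\times e'\times I_w$, regarding $e'$ as a side of the hexagon. We orient all the pieces in advance, and direct the arcs in $\partial D_e$ so that the resulting manifold is oriented.
\item For a vertex $v$, consider the sets $S^1_v\times I_u\times D_{\{u,v\}}$ at the ends of the segments $e'$ near $v$, and the products of $S^1_v\times I_u\times I_w$ with the sides of the hexagons $\{u,v,w\}'$ near $v$. Their union is a codimension zero submanifold $S^1_v\times H_v$ of the boundary. Here $H_v$ is an orientable $3$-manifold made of $0$-handles and $1$-handles. Embed $H_v$ in $S^3$, and attach $M_v=S^1_v\times D^4$ along $S^1_v\times H_v$.
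\end{itemize}
Call the resulting compact PL manifold $M_0$.

Project each $M_\gs$ to $T^\gs$, and then collapse each arc $I_v$ to the base point. These maps agree on overlaps and define a map $M_0\to X_L$. An intersection of pieces is nonempty exactly when their indices form a chain $\gs_0<\dots<\gs_j$, and it is then mapped to $T^{\gs_0}$ by a homotopy equivalence. By the gluing lemma for homotopy equivalences,
\[ M_0\simeq Y:=\bigcup T^{\gs_0}\times[\gs_0,\dots,\gs_j]\ \subset\ X_L\times L , \]
where the union is over the simplices of the barycentric subdivision of $L$. Under the projection $Y\to X_L$, the inverse image of the base point is $L$, and every other point inverse is a cone. Hence $Y/L\to X_L$ is a homotopy equivalence \cite{smale}.

By general position, the map $L\subset Y\simeq M_0$ is homotopic to a PL embedding in the interior of $M_0$. Let $U$ be a regular neighborhood of the image. It is acyclic, so $\partial U$ is a PL homology $4$-sphere. By \cite[Corollary, p.~71]{ker}, every PL homology $4$-sphere bounds a compact contractible PL manifold. Replace $U$ by such a manifold $C$. We get a $5$-manifold $M_1$ with
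\[ M_1\simeq M_1/C=M_0/U\simeq Y/L\simeq X_L . \]
The group $A_L$ acts properly on its contractible universal cover.
\end{proof}

\begin{theorem}\label{t:four}
Let $L$ be a $2$-dimensional flag complex. Then $\actdim A_L\le4$ if and only if $L$ is two-sided. Moreover, $\actdim A_L\ge3$, with equality if and only if $L$ is a single triangle.
\end{theorem}

\begin{proof}
A manifold homotopy equivalent to $T^3$ has dimension at least $3$, and is closed if its dimension is $3$. In the latter case $A_\gD$ has finite index in $A_L$, so $L=\gD$. This proves the second statement. Necessity in the first statement is Lemma~\ref{l:twosided}.

Call a triangle $\gD$ \emph{peripheral} if one color suffices for it. This means that whenever there is a fin opposite to $v\in\gD$, the vertex $v$ has no neighbors outside $\gD$. We prove the following by induction on the number of vertices: if $L$ is two-sided, then $X_L$ is homotopy equivalent to a compact $4$-manifold in which, for each peripheral $\gD$, the torus $T^\gD$ is represented by a boundary component homeomorphic to $T^3$.

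Suppose that some triangle $\gD$ is not peripheral. Its coloring expresses $L$ as a union of two proper full subcomplexes which intersect in $\gD$, and $\gD$ is peripheral in both. Two-sidedness and peripherality are inherited by full subcomplexes. So we can glue the two manifolds given by induction along $T^\gD$.

Now suppose that every triangle is peripheral. If an edge $e$ lies in $m\ge2$ triangles, then the third vertex of each has valence two. Call the union of these triangles a \emph{book} with \emph{spine} $e$, and associate to it the product of $T^e$ with a disk with $m$ holes. A triangle which shares no edge with another triangle will also be called a book. It is its own spine, and we associate to it $T^3\times[0,1]$. Different books meet only in vertices of their spines.

Each of these manifolds has a boundary component for each of its triangles, and one further \emph{outer} component, which carries the generators of the spine. Form their boundary connected sum along the outer components, together with a copy of $S^1\times D^3$ for each vertex which lies in no book. Then attach $2$-handles along the outer boundary. For a vertex lying in $r\ge2$ books, attach $r-1$ handles to identify the $r$ copies of its generator. For an edge lying in no triangle, attach a handle along the corresponding commutator. All the generators involved are carried by the outer boundary, which is a connected orientable $3$-manifold. So the attaching circles can be embedded disjointly and framed. The result is homotopy equivalent to $X_L$ and has the required boundary components.
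\end{proof}

\section{The Action Dimension Conjecture}

Let $A$ be a finitely generated Artin group, not necessarily right-angled, and let $L$ be the nerve of its Coxeter group. We use two known results.
\begin{itemize}
\item (Davis--Huang \cite{dh}.) There is a flag subdivision $L_\oslash$ of $L$ such that the cone on $OL_\oslash$ embeds coarsely in $A$. Consequently, $\vk^m(OL_\oslash)\ne0$ implies $\actdim A\ge m+2$.
\item (Davis--Leary \cite{dl}.) The $\ell^2$-Betti number in degree $l+1$ of the universal cover of the Salvetti complex of $A$ is $\dim\redh_l(L;\QQ)$.
\end{itemize}
The $K(\pi,1)$-Conjecture for $A$ says that its Salvetti complex is aspherical, as it is for a RAAG.

\begin{theorem}\label{t:conj}
Let $A$ be an Artin group with nerve $L$. If $\redh_l(L;\zz/2)\ne0$, then $\actdim A\ge2l+2$. If the Salvetti complex of $A$ is aspherical, in particular if $A$ is right-angled, then $A$ satisfies the Action Dimension Conjecture.
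\end{theorem}

\begin{proof}
For the first statement, apply Theorem~\ref{t:alldegrees} to $L_\oslash$. For the second, suppose $b^{(2)}_{l+1}(A)\ne0$. Then $\redh_l(L;\QQ)\ne0$. So $\redh_l(L;\zz)$ has an infinite cyclic summand, and $\redh_l(L;\zz/2)\ne0$.
\end{proof}

\begin{remark}
A proof of the $K(\pi,1)$-Conjecture for all finitely generated Artin groups has been announced in the preprint \cite{oai}. Granting it, Theorem~\ref{t:conj} gives the Action Dimension Conjecture for all of them. Nothing else in this paper depends on that preprint.
\end{remark}

\begin{remark}
By \cite{aos}, the mod $p$ homology growth of $A_L$ in degree $l+1$ is $\dim\redh_l(L;\zz/p)$. So for RAAGs the conjecture remains true when $\ell^2$-Betti numbers are replaced by mod $2$ homology growth. For odd $p$, the counterexamples of \cite{aos} to the mod $p$ Singer Conjecture start from a $k$-complex $L$ with $H_k(L;\zz/p)\ne0$ and an action of $A_L$ on a contractible $(2k+1)$-manifold. Theorem~\ref{t:six} shows that no such action exists when $k=2$.
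\end{remark}

\end{document}
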